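\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\title[Sharp gap conditions for Lipschitz bounds]{Sharp gap conditions for Lipschitz bounds under $(p,q)$-growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider local minimizers of scalar functionals $\int_\Omega F(\nabla u)-fu\,dx$, where $F$ is convex with controlled $(p,q)$-growth. We show that they are locally Lipschitz for all $1<p<q<\infty$ in dimension two, and precisely in the range $\frac1p-\frac1q\le\frac12$ in dimension three. In higher dimensions we enlarge the known range, and we find the critical value of $q$ whenever $p\le2$. For $n\ge3$ the forcing term is only assumed to lie in $L^{n,1}$. The main tool is an integrability estimate for the stress $\partial F(\nabla u)$ that does not depend on the ellipticity of $F$. We also construct bounded minimizers that are not Lipschitz in all dimensions $n\ge13$, and for every $q>p+2$ if the dimension is large.
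\end{abstract}

\maketitle

\section{Introduction}

This paper is about the range of growth exponents for which local minimizers of
\begin{equation}\label{eq:int}
\mathcal F(w;\Omega):=\int_\Omega F(\nabla w)-fw\,dx
\end{equation}
are locally Lipschitz. Here $\Omega\subset\R^n$ is open and bounded, and $n\ge2$. For the Poisson equation, $f\in L^{n,1}$ is the best Lorentz condition that forces a bounded gradient. Beck and Mingione \cite{BM} showed that for $n\ge3$ it remains sufficient for many nonuniformly elliptic problems. Accordingly, we set
\[
X:=L^{n,1}\quad\text{if }n\ge3,\qquad X:=L^{m_0}\ \text{ with a fixed $m_0>2$}\quad\text{if }n=2.
\]
We use the class of integrands considered by Bella and Sch\"affner \cite{BS}, whose study goes back to Marcellini \cite{Mar}.

\begin{assumption}\label{ass}
The function $F:\R^n\to[0,\infty)$ is convex and of class $C^2$ away from the origin. There are $1<p<q<\infty$, $0<\nu\le\Lambda$ and $\mu\in[0,1]$ such that, for $z\ne0$ and $\xi\in\R^n$,
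\[
\begin{cases}
\nu(\mu^2+|z|^2)^{\frac p2}\le F(z)\le\Lambda(\mu^2+|z|^2)^{\frac q2}+\Lambda(\mu^2+|z|^2)^{\frac p2},\\
|\partial^2F(z)|\le\Lambda(\mu^2+|z|^2)^{\frac{q-2}2}+\Lambda(\mu^2+|z|^2)^{\frac{p-2}2},\\
\partial^2F(z)\xi\cdot\xi\ge\nu(\mu^2+|z|^2)^{\frac{p-2}2}|\xi|^2.
\end{cases}
\]
\end{assumption}

\begin{definition}
A function $u\in W^{1,1}_{\rm loc}(\Omega)$ is a local minimizer of \eqref{eq:int} if $F(\nabla u)\in L^1_{\rm loc}(\Omega)$ and $\mathcal F(u;\Omega')\le\mathcal F(u+\varphi;\Omega')$ whenever $\Omega'\Subset\Omega$ is open and $\varphi\in W^{1,1}(\Omega)$ has compact support in $\Omega'$.
\end{definition}

Our results involve the three conditions
\begin{gather}
\frac qp<1+\frac2{n-1},\label{eq:old}\\
\frac1p-\frac1q\le\frac1{n-1},\label{eq:bdd}\\
q<\max\{p+2,\ 1+\lambda_n(p-1)\},\label{eq:gap}
\end{gather}
where
\[
\lambda_2=\lambda_3:=\infty,\qquad\lambda_4:=10+4\sqrt6,\qquad\lambda_n:=\frac{n+1+\sqrt{(n-1)^2+16}}{2(n-4)}>\frac n{n-4}\quad(n\ge5).
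\]
Condition \eqref{eq:bdd} is the one under which Hirsch and Sch\"affner \cite{HS} proved local boundedness. Condition \eqref{eq:gap} holds automatically when $n\le3$.

\begin{theorem}\label{T:1}
Let Assumption~\ref{ass} hold, let $f\in X(\Omega)$, and let $u$ be a local minimizer of \eqref{eq:int}. Then $\nabla u\in L^\infty_{\rm loc}(\Omega)$ in each of the following cases:
\begin{enumerate}
\item[(a)] \eqref{eq:old} holds;
\item[(b)] \eqref{eq:bdd} and \eqref{eq:gap} hold;
\item[(c)] $u$ is locally bounded, \eqref{eq:gap} holds, and either $f\equiv0$ or $p\ge1+\frac1n$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:2}
Let $1<p<q$ and $f\equiv0$. There are a smooth $F$ satisfying Assumption~\ref{ass} with $\mu=1$, a domain $\Omega$ and a local minimizer that is
\begin{enumerate}
\item[(i)] not locally bounded, if $\frac qp>1+\frac2{n-1}$ and $\frac1p-\frac1q>\frac1{n-1}$;
\item[(ii)] bounded but not locally Lipschitz, if $n\ge13$ and $q\ge600p$;
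\item[(iii)] bounded but not locally Lipschitz, if $q>p+2$ and $n\ge n_0(p,q)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C}
Suppose that $n\le3$ or $p\le\max\{2,\sqrt{2n-1}-1\}$, and set
\[
q_*:=\max\Bigl\{\frac{(n+1)p}{n-1},\ \frac{(n-1)p}{(n-1-p)_+}\Bigr\}\in(p,\infty].
\]
Under Assumption~\ref{ass}, local minimizers with $f\in X(\Omega)$ are locally Lipschitz if $q<q_*$, and need not be if $q>q_*$. For $n=3$ they are also locally Lipschitz if $q=q_*$.
\end{corollary}

\begin{remark}
The main theorem of \cite{BS} assumes $n\ge3$ and
\[
\frac qp<1+\min\Bigl\{\frac2{n-1},\frac{4(p-1)}{p(n-3)}\Bigr\}.
\]
Part (a) of Theorem~\ref{T:1} removes the second restriction. For $f\equiv0$, the best earlier conditions known to us are \eqref{eq:old} (see \cite{BS20,BS}, and \cite{Sch} for $n=2$), and \eqref{eq:bdd} together with $q<p+2$ (see \cite{BF,HS,AT1}). Bounded minimizers with $f\in L^{n,1}$ are treated in \cite{AT2} under a smaller gap. For $p=2$ these results give $q<6$ if $n=2$ and $q<4$ if $n=3,4$. Theorem~\ref{T:1} allows every $q$ if $n=2,3$, and the optimal range $q\le6$ if $n=4$.
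\end{remark}

The proofs in \cite{BM,BS,Sch} treat $\partial_iu$ as a solution of a linear equation and keep track of its ellipticity ratio. The linear estimates in \cite{BS,Sch} are essentially optimal, so a larger range needs nonlinear information. We obtain it from the following estimate for the stress, in which no bound on $\partial^2F$ appears. Throughout, $\jp z:=(1+|z|^2)^{1/2}$.

\begin{proposition}\label{P:stress}
Let $q>1$ and let $F\in C^\infty(\R^n)$ be superlinear, with $\partial^2F>0$ and $0\le F(z)\le K\jp z^q$. Let $u\in C^\infty(B_1)$, $\sigma:=\partial F(\nabla u)$ and $f:=-\divv\sigma$. Assume that $\|f\|_{L^n(B_1)}\le K$ and that $|u(x)-u(y)|\le K|x-y|^\alpha$ in $B_1$ for some $\alpha\in[0,1)$. Then
\[
\|\sigma\|_{L^t(B_r)}\le C(n,q,K,\alpha,t,r)\qquad\text{for all $r<1$ and }1\le t<t_0:=2+\frac2{(q-1)(1-\alpha)}.
\]
\end{proposition}

This starts a bootstrap. H\"older continuity of $u$ gives integrability of $\sigma$, a Caccioppoli inequality turns this into integrability of $\nabla u$, and Morrey's inequality on spheres returns a new H\"older exponent. Since $t_0>2$, the exponent always improves if the spheres have dimension at most two.

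One might expect \eqref{eq:bdd} alone to imply Lipschitz continuity in every dimension. No gap condition is needed for bounded minimizers of orthotropic functionals \cite{BB}, nor in the plane under an additional relation between $\partial F$ and $\partial^2F$ \cite{DKK}. By Theorems~\ref{T:1} and \ref{T:2}(ii), this expectation is correct for $n\le3$ and false for $n\ge13$. We do not decide it for $4\le n\le12$. We also do not claim that $\lambda_n$ is optimal for $n\ge4$.

For $q\ge2$, Theorem~\ref{T:2}(i) is the classical example of Giaquinta \cite{Gia} and Marcellini \cite{Mar}; for $q<2$ their integrand has to be changed to meet the upper bound on $\partial^2F$. Part (iii) shows that $p+2$ is the optimal dimension-free threshold for bounded minimizers, for each $p>1$. Bounded irregular minimizers of autonomous functionals of \emph{linear} growth were recently found in the plane by De Filippis \cite{DF} and Gmeineder \cite{Gm}. By Theorem~\ref{T:1}, no such example exists under Assumption~\ref{ass} when $n\le3$.

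\section{Preliminaries}

\subsection{Preliminary lemmata}
We write $S_\varrho:=\partial B_\varrho$. The first lemma is a simple version of the choice of cut-off functions in \cite{BS20,HS}.

\begin{lemma}\label{L:cutoff}
Let $0<r<R$ and $0\le g_1,g_2\in L^1(B_R)$. Call $\varrho\in(r,R)$ good if $\int_{S_\varrho}g_i\le\frac3{R-r}\int_{B_R}g_i$ for $i=1,2$. There is a Lipschitz function $0\le\eta\le1$ with $\eta=1$ on $B_r$, $\eta=0$ outside $B_R$ and $|\nabla\eta|\le\frac3{R-r}$, such that $\nabla\eta(x)=0$ for a.e.\ $x$ for which $|x|$ is not good.
\end{lemma}

\begin{proof}
The set $I$ of good radii has measure at least $\frac{R-r}3$. Take $\eta(x):=|I\cap(|x|,\infty)|/|I|$.
\end{proof}

The next statement follows from Young's inequality and \cite[Lemma~6.1]{Giu}.

\begin{lemma}\label{L:iter}
Let $Z\ge0$ be bounded on $[r_0,R_0]\subset[0,1]$, and let $A,\kappa>0$ and $\theta\in[0,1)$. If
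\[
Z(r)\le\tfrac12Z(R)+A(R-r)^{-\kappa}(1+Z(R)^\theta)\qquad\text{for }r_0\le r<R\le R_0,
\]
then $Z(r_0)\le C(A,\kappa,\theta,R_0-r_0)$.
\end{lemma}

We use Stampacchia's level set argument in the following form.

\begin{lemma}\label{L:level}
Let $v\ge0$ be integrable with $|\{v>0\}|\le a_0$, and set $a_i:=2^{-i}a_0$. Let $\omega>0$ be such that $\int(v-k)_+\le a\,\omega(a)$ whenever $k\ge0$, $0<a\le a_0$ and $|\{v>k\}|\le a$. Then $v\le2\sum_{i\ge0}\omega(a_i)$ a.e.
\end{lemma}

\begin{proof}
If $|\{v>k\}|\le a$, Chebyshev's inequality gives $|\{v>k+2\omega(a)\}|\le a/2$. Iterate.
\end{proof}

To verify the hypothesis we use Sobolev's inequality: if $v\in W^{1,1}(\R^n)$, $k\ge0$ and $|\{v>k\}|\le a$, then
\begin{equation}\label{eq:sob}
\int(v-k)_+\le C(n)\,a^{\frac1n}\int_{\{v>k\}}|\nabla v|.
\end{equation}

\subsection{Rearrangements and Lorentz spaces}
Let $f^*$ be the non-increasing rearrangement of $|f|$. Then $\|f\|_{L^{n,1}}:=\int_0^\infty t^{1/n}f^*(t)\frac{dt}t$, and $\int_Ef^2\le\int_0^{|E|}(f^*)^2$ for measurable $E$. For $a_0\le|B_1|$ and $a_i=2^{-i}a_0$ we have
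\begin{equation}\label{eq:lorentz}
\sum_{i\ge0}a_i^{\frac1n}\Bigl(\fint_0^{a_i}(f^*)^2\Bigr)^{\frac12}\le C\|f\|_X.
\end{equation}
For $n=2$ this follows from H\"older's inequality. For $n\ge3$ the left side is at most
\[
\sum_{i\ge0}a_i^{\frac1n-\frac12}\sum_{l>i}a_l^{\frac12}f^*(a_l)\le C\sum_{l\ge1}a_l^{\frac1n}f^*(a_l)\le C\|f\|_{L^{n,1}}.
\]

\section{Contact sets and proof of Proposition~\ref{P:stress}}

The proof is an Aleksandrov--Bakelman--Pucci argument with sliding test functions, as in \cite{Sa}. We replace paraboloids by the Hopf--Lax kernel of $F$, so that the contact map is ${\rm id}+\tau\sigma$. Its Jacobian is estimated by the arithmetic-geometric mean inequality, as in transport proofs of Sobolev inequalities \cite{CNV}. The key point is that the equation cancels the terms of first order in $\tau$.

\begin{proof}[Proof of Proposition~\ref{P:stress}]
The Legendre transform $F^*$ is smooth, and it satisfies $F^*(0)\le0$ and $F^*(\xi)\ge c|\xi|^{q'}-C$, where $q'=\frac q{q-1}$. Let $\frac12\le r<R<1$. Choose $\zeta\in C_c^\infty(B_{(r+R)/2};[0,1])$ with $\zeta=1$ on $B_r$ and $|\nabla\zeta|^2+|\nabla^2\zeta|\le C(R-r)^{-2}$. Set $\eta:=\zeta^2$ and $A:=\partial^2F(\nabla u)$.

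\step 1 The contact set.

Given $\tau\in(0,1]$ and $x\in\operatorname{supp}\eta$, let $y$ minimize $u(y)+\tau F^*(\frac{x-y}\tau)$ over $\overline B_R$, and put $\xi:=\frac{x-y}\tau$. Comparison with the point $x$ gives $F^*(\xi)\le K\tau^{\alpha-1}|\xi|^\alpha$. Since $t_0=2\frac{q'-\alpha}{1-\alpha}$, it follows that
\[
|\xi|\le\ell:=C_1\tau^{-2/t_0}.
\]
We regard $\ell$ as the free parameter and assume $\ell\ge\ell_0:=C_2(R-r)^{-2/(t_0-2)}$, with $C_2$ large. Then $\tau\le1$ and $|x-y|\le\tau\ell<\frac{R-r}2$. Hence $y$ is an interior minimum point, so $\sigma(y)=\xi$ and $y$ belongs to the compact set
\[
\Gamma:=\{y\in\overline B_R:\ |\sigma(y)|\le\ell,\ \ \tau\nabla^2u(y)+A(y)^{-1}\ge0\}.
\]
Thus the image of $\Gamma$ under $y\mapsto y+\tau\sigma(y)$ contains $\operatorname{supp}\eta$.

\step 2 The complement of $\Gamma$ is small.

On $\Gamma$ the matrix $I+\tau\nabla\sigma=A(A^{-1}+\tau\nabla^2u)$ has non-negative real eigenvalues and trace $n-\tau f$. Therefore
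\[
0\le\det(I+\tau\nabla\sigma)\le\Bigl(1-\frac{\tau f}n\Bigr)^n\le1-\tau f+C(\tau^2f^2+\tau^n|f|^n).
\]
Set $Z(R):=1+\int_{B_R}|\sigma|^2$. The area formula and Taylor's formula give
\[
\int\eta\le\int_\Gamma\eta(y+\tau\sigma)\det(I+\tau\nabla\sigma)\,dy\le\int_\Gamma\eta+\tau\int_\Gamma(\sigma\cdot\nabla\eta-f\eta)+\frac{C\tau^2Z(R)}{(R-r)^2}.
\]
By the equation, $\sigma\cdot\nabla\eta-f\eta$ has integral zero over $B_R$. So its integral over $\Gamma$ is minus its integral over $B_R\setminus\Gamma$. There we use
\[
\tau|\sigma\cdot\nabla\eta-f\eta|\le\tfrac12\eta+C\tau^2(|\sigma|^2|\nabla\zeta|^2+f^2)
\]
and obtain
\begin{equation}\label{eq:weak}
|B_r\cap\{|\sigma|>\ell\}|\le\int_{B_R\setminus\Gamma}\eta\le C(R-r)^{-2}\ell^{-t_0}Z(R)\qquad\text{for all }\ell\ge\ell_0.
\end{equation}

\step 3 Conclusion.

Integrating \eqref{eq:weak} against $2\ell\,d\ell$ and enlarging $C_2$, we find
\[
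Z(r)\le C\ell_0^2+C(R-r)^{-2}\ell_0^{2-t_0}Z(R)\le C\ell_0^2+\tfrac12Z(R).
\]
Lemma~\ref{L:iter} bounds $Z(r)$ for every $r<1$. Inserting this bound in \eqref{eq:weak} proves the proposition.
\end{proof}

\section{A priori estimates for regularized integrands}

The following is assumed in the whole section.

\begin{assumption}\label{ass:reg}
Let $1<p<q$ and $K\ge1$. The integrand $F\in C^\infty(\R^n)$ satisfies $\partial^2F>0$, $K^{-1}|z|^p\le F(z)\le K\jp z^q$, and
\[
K^{-1}|z|^{p-2}I\le\partial^2F(z)\le K|z|^{q-2}I\qquad\text{for }|z|\ge2.
\]
The function $u\in C^\infty(B_1)$ solves $-\divv\partial F(\nabla u)=f$, and $\|f\|_{X(B_1)}\le K$.
\end{assumption}

We abbreviate $z:=\nabla u$, $H:=\nabla^2u$, $\sigma:=\partial F(z)$ and $A:=\partial^2F(z)$. Constants hidden in $\lesssim$ depend only on $K,n,p,q,m_0$ and on the fixed exponents and radii under discussion. A function is \emph{controlled} in a space $Y$ if its norm in $Y(B_r)$ is $\lesssim1$ for every $r<1$. Radii $r<R$ vary in an arbitrary fixed interval $[\frac12,R_0]$ with $R_0<1$. By convexity,
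\begin{equation}\label{eq:coerc}
\sigma\cdot z\ge K^{-1}|z|^p-K,\qquad\text{and hence}\qquad\jp z^{p-1}\lesssim\jp\sigma.
\end{equation}
For compactly supported Lipschitz vector fields $\varphi$, the differentiated equation reads
\begin{equation}\label{eq:diff}
\sum_l\int A\nabla z_l\cdot\nabla\varphi_l=-\int f\divv\varphi.
\end{equation}
The first inequality below is of standard type. In the second, a derivative is moved off the stress, as in \cite{FF}.

\begin{lemma}[Caccioppoli inequalities]\label{L:caccio}
For $b\ge0$ set
\[
W:=\max\{|z|,3\}^{\frac b2+p-1},\qquad E:=\mathbf 1_{\{|z|>3\}}|z|^{b+2p-4}|H|^2,
\]
so that $|\nabla W|^2\lesssim E$. For all $\eta\in C_c^2(B_1;[0,1])$,
\begin{align}
\int\eta^2E+W^2|\nabla\eta|^2&\lesssim1+\int\jp z^{b+p+q-2}|\nabla\eta|^2,\label{eq:C1}\\
\int\eta^2E+W^2|\nabla\eta|^2&\lesssim1+\int\jp\sigma^2\jp z^b\bigl(|\nabla\eta|^2+|\nabla^2\eta|\bigr).\label{eq:C2}
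\end{align}
By approximation, \eqref{eq:C1} extends to Lipschitz cut-off functions.
\end{lemma}

\begin{proof}
Let $V=V(z):=(|z|^{b+p-1}-2^{b+p-1})_+\frac z{|z|}$. Both $V$ and its spatial gradient vanish a.e.\ on $\{|z|\le2\}$. For $|z|>2$ the matrix $V':=\partial V(z)$ is symmetric and non-negative, and $z$ is an eigenvector with eigenvalue $(b+p-1)|z|^{b+p-2}$. The other eigenvalues are at most $|z|^{b+p-2}$, and are comparable to this number if $|z|>3$. Hence $\mathcal D:=\mathbf 1_{\{|z|>2\}}\tr(V'HAH)$ satisfies
\begin{equation}\label{eq:D}
E\lesssim\mathcal D,\qquad|\divv V|^2\lesssim\jp z^b\mathcal D,\qquad AHV\cdot HV\lesssim\jp z^{b+p}\mathcal D.
\end{equation}
Here we used $\tr(V'H)^2\le\tr V'\,\tr(V'H^2)$ and $V\otimes V\lesssim|z|^{b+p}V'$. Choosing $\varphi=\eta^2V$ in \eqref{eq:diff} gives
\[
\int\eta^2\mathcal D=-\int AHV\cdot\nabla\eta^2-\int f\divv(\eta^2V)=:I_1+I_2.
\]
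By \eqref{eq:D} and $|V|\lesssim\jp z^{b/2}W$,
\[
|I_2|\le\frac14\int\eta^2\mathcal D+C\int W^2|\nabla\eta|^2+C\int\eta^2f^2\jp z^b.
\]
Since $p>1$, we have $\jp z^b\le\e W^2+C_\e$ for every $\e>0$. Sobolev's inequality gives $\int f^2(\eta W)^2\lesssim\int\eta^2\mathcal D+W^2|\nabla\eta|^2$. Thus
\[
|I_2|\le\frac12\int\eta^2\mathcal D+C\int W^2|\nabla\eta|^2+C.
\]
We estimate $I_1$ in two ways. The Cauchy--Schwarz inequality for $A$ and \eqref{eq:D} yield
\[
|I_1|\le\frac14\int\eta^2\mathcal D+C\int\jp z^{b+p+q-2}|\nabla\eta|^2.
\]
Alternatively, we write $AHV=\sum_lV_l\partial_l\sigma$ and integrate by parts:
\begin{align*}
I_1&=\int(\sigma\cdot\nabla\eta^2)\divv V+\sigma\cdot\nabla^2(\eta^2)V\\
&\le\frac14\int\eta^2\mathcal D+C\int\jp\sigma^2\jp z^b\bigl(|\nabla\eta|^2+|\nabla^2\eta|\bigr),
\end{align*}
by \eqref{eq:D} and \eqref{eq:coerc}. Finally, $W^2\lesssim\jp z^{b+p+q-2}$ and $W^2\lesssim\jp\sigma^2\jp z^b$.
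\end{proof}

For $\rho\ge1$, we say that $(\mathrm H_\rho)$ holds if $u$ is controlled in $C^{0,1-1/\rho}$, which means $L^\infty$ if $\rho=1$. The next lemma combines Proposition~\ref{P:stress} with an interpolation argument of the kind used in \cite{BF,DM}.

\begin{lemma}\label{L:integr}
If $(\mathrm H_\rho)$ holds, then $\nabla u$ is controlled in $L^s$ for all
\[
s<s(\rho):=2(p-1+\rho)\Bigl(1+\frac\rho{q-1}\Bigr).
\]
If in addition $q-p<2\rho$, then $\nabla u$ is controlled in $L^s$ for all $s<\infty$.
\end{lemma}

\begin{proof}
Let $b\ge0$ and $s:=b+2(p-1+\rho)$, and let $\eta$ be a standard cut-off function between $B_r$ and $B_R$. For $M\ge4$ set $u_M(x):=\inf_{y\in B_{R_0}}(u(y)+\frac M2|x-y|)$. In $B_{R_0}$ we have $|\nabla u_M|\le\frac M2$ and, by $(\mathrm H_\rho)$, $0\le u-u_M\lesssim M^{1-\rho}$. Take $0\le\chi\in C_c^\infty(1,8)$ with $\chi=1$ on $[2,4]$. Integration by parts gives
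\begin{align*}
\frac12\int\eta^2\chi\bigl(\tfrac{|z|}M\bigr)|z|^2&\le\int\eta^2\chi\bigl(\tfrac{|z|}M\bigr)z\cdot\nabla(u-u_M)\\
&\lesssim M^{1-\rho}\int_{\{M<|z|<8M\}}\eta^2|H|+M\eta|\nabla\eta|.
\end{align*}
Multiply by $M^{s-2}$ and sum over $M=4,8,16,\dots$ to get
\[
\int\eta^2\jp z^s\lesssim1+\int\eta\jp z^{\frac s2}\bigl(\eta E^{\frac12}+W|\nabla\eta|\bigr).
\]
Hence $Z(r):=\int_{B_r}\jp z^s\lesssim1+\int\eta^2E+W^2|\nabla\eta|^2$.

For $2\le t<2+\frac{2\rho}{q-1}$ choose $b=(t-2)(p-1+\rho)$, so that $s=t(p-1+\rho)$. Then \eqref{eq:C2}, H\"older's inequality and Proposition~\ref{P:stress} give $Z(r)\lesssim(R-r)^{-2}Z(R)^{1-2/t}$. If $q-p<2\rho$, then $\theta:=(b+p+q-2)/s<1$ for every $b$, and \eqref{eq:C1} gives $Z(r)\lesssim(R-r)^{-2}Z(R)^\theta$. In both cases Lemma~\ref{L:iter} applies.
\end{proof}

For solutions, Morrey's embedding gains one dimension.

\begin{lemma}\label{L:morrey}
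Set $d:=n-1$ if $f\equiv0$, and $d:=\max\{n-1,n(2-p)\}$ otherwise. If $|u|\le K$ and $\nabla u$ is controlled in $L^s$ for some $s>d$, then $(\mathrm H_\rho)$ holds for $1\le\rho<s/d$.
\end{lemma}

\begin{proof}
Let $0<\alpha<1-\frac ds$ and $\e:=s(1-\alpha)-d>0$. Fix $\frac12\le r_0<R_0<1$. Write $\tau_hu:=u(\cdot+h)-u$ and
\[
r(h):=r_0+|h|^\e,\qquad m(h):=\sup_{B_{r(h)}}|\tau_hu|.
\]
We claim that, for all $h\ne0$ with $r(2h)+2|h|<R_0$,
\begin{equation}\label{eq:dyadic}
m(h)\le\tfrac12m(2h)+C|h|^\alpha.
\end{equation}
Since $\alpha<1$ and $m\le2K$, iterating \eqref{eq:dyadic} gives $m(h)\lesssim|h|^\alpha$, which proves the lemma.

Let $w:=\tau_hu$. There is $\varrho\in(r(h),r(2h))$ with $\int_{S_\varrho}|h|^{-s}|w|^s+|\nabla w|^s\lesssim|h|^{-\e}$. As $s>n-1$,
\[
\sup_{S_\varrho}|w|\lesssim\|w\|_{L^s(S_\varrho)}^{1-\frac{n-1}s}\|w\|_{W^{1,s}(S_\varrho)}^{\frac{n-1}s}\lesssim|h|^\alpha.
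\]
Put $k_0:=\max\{\sup_{S_\varrho}|w|,\frac12m(2h)\}$ and $v:=(w-k_0)_+\mathbf 1_{B_\varrho}$, a Lipschitz function on $\R^n$. We show that $v\lesssim|h|^\alpha$. The same argument applies to $-w$, and \eqref{eq:dyadic} follows.

For $k\ge0$, the equation and Sobolev's inequality give
\begin{equation}\label{eq:comp}
\int_{\{v>k\}}\tau_h\sigma\cdot\tau_hz=\int\tau_hf\,(v-k)_+\le C_0\int_{\{v>k\}}|\tau_hz|.
\end{equation}
If $f\equiv0$, strict monotonicity of $\partial F$ shows that $v=0$. In general, let $g:=(1+|z|+|z(\cdot+h)|)^{(2-p)_+}$. Where $|\tau_hz|\ge8$, a quarter of the segment from $z$ to $z(\cdot+h)$ lies outside $B_2$, so $\tau_h\sigma\cdot\tau_hz\gtrsim|\tau_hz|^2/g$. Thus $2C_0|\tau_hz|\le\tau_h\sigma\cdot\tau_hz+Cg$ everywhere. If $|\{v>k\}|\le a$, then \eqref{eq:comp} implies
\[
\int_{\{v>k\}}|\nabla v|\lesssim\int_{\{v>k\}}g\lesssim a^{1-\theta},\qquad\theta:=\frac{(2-p)_+}s<\frac1n.
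\]
If $v(x)>0$, then $w(x+h)=\tau_{2h}u(x)-w(x)<k_0$, and so $v(x+h)=0$. Integration along the segments $[x,x+h]$ therefore gives $\int(v-k)_+\le|h|\int_{\{v>k\}}|\nabla v|$. Together with \eqref{eq:sob}, this allows us to apply Lemma~\ref{L:level} with $\omega(a)=C\min\{|h|,a^{1/n}\}a^{-\theta}$. We obtain $v\lesssim|h|^{1-n\theta}\log\frac1{|h|}\lesssim|h|^\alpha$.
\end{proof}

\begin{lemma}\label{L:infty}
If $\nabla u$ is controlled in $L^s$ for $s=n(1+\frac{q-p}2)$, then it is controlled in $L^\infty$.
\end{lemma}

\begin{proof}
Suppose that $L:=\sup_{B_R}|z|\ge8$. Let $\psi\ge\frac L4$ be Lipschitz with $\psi=\frac L4$ on $B_r$, $\psi=L$ on $S_R$ and $|\nabla\psi|\le\frac L{R-r}$. Set $v:=(|z|-\psi)_+\mathbf 1_{B_R}$, so that $|\{v>0\}|\lesssim L^{-s}$. We use $\varphi=(v-k)_+\frac z{|z|}$ in \eqref{eq:diff}. With $P:=I-\frac{z\otimes z}{|z|^2}$ and $\theta:=\frac{(v-k)_+}{|z|}\in[0,1]$, this gives
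\[
\int_{\{v>k\}}A(\nabla v+\nabla\psi)\cdot\nabla v+\theta\tr(PHAH)\lesssim\int_{\{v>k\}}|f|\bigl(|\nabla v|+\theta|HP|\bigr).
\]
On $\{v>0\}$ we have $L^{p-2}I\lesssim A\lesssim L^{q-2}I$. By Young's inequality,
\[
\int_{\{v>k\}}|\nabla v|^2\lesssim\int_{\{v>k\}}\frac{L^{2+q-p}}{(R-r)^2}+L^{4-2p}f^2.
\]
By \eqref{eq:sob}, Lemma~\ref{L:level} applies with $a_0\lesssim L^{-s}$ and
\[
\omega(a)=Ca^{\frac1n}\Bigl(\frac{L^{s/n}}{R-r}+L^{2-p}\Bigl(\fint_0^a(f^*)^2\Bigr)^{\frac12}\Bigr).
\]
Using \eqref{eq:lorentz} and $p>1$, we find
\[
\sup_{B_r}|z|\le\frac L4+\frac C{R-r}+CL^{2-p}\le\frac L2+\frac C{R-r}.
\]
The resulting bound is trivial if $L<8$, and Lemma~\ref{L:iter} concludes the proof.
\end{proof}

\begin{lemma}\label{L:apriori}
The gradient $\nabla u$ is controlled in $L^\infty$ in each of the following cases:
\begin{enumerate}
\item[(A)] $n\ge4$, \eqref{eq:old} holds, and $\|\nabla u\|_{L^p(B_1)}\le K$;
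\item[(B)] $|u|\le K$, \eqref{eq:gap} holds, and at least one of $f\equiv0$, $p\ge1+\frac1n$ and \eqref{eq:bdd} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{L:infty} it is enough to control $\nabla u$ in $L^s$ for every finite $s$.

\step 1 Case (A). We argue on spheres, as in \cite{BS20}. Fix $b\ge0$ and let $Z(r):=\int_{B_r}W^2+|\nabla W|^2$. By \eqref{eq:old}, $\jp z^{b+p+q-2}\lesssim\jp z^{\frac{2p}{n-1}}W^{2\theta}$ for some $\theta\in(0,1)$. Take $\eta$ from Lemma~\ref{L:cutoff} with $g_1=\jp z^p$ and $g_2=W^2+|\nabla W|^2$. For a.e.\ good $\varrho$, the inequalities of H\"older and Sobolev on $S_\varrho$ give
\[
\int_{S_\varrho}\jp z^{b+p+q-2}\lesssim\Bigl(\int_{S_\varrho}g_1\Bigr)^{\frac2{n-1}}\Bigl(\int_{S_\varrho}g_2\Bigr)^\theta\lesssim(R-r)^{-2}Z(R)^\theta.
\]
Since $W\lesssim1$ on half of $B_r$, Poincar\'e's inequality and \eqref{eq:C1} yield $Z(r)\lesssim1+(R-r)^{-4}Z(R)^\theta$. Now apply Lemma~\ref{L:iter} and recall that $b$ is arbitrary.

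\step 2 In case (B) we claim that
\begin{equation}\label{eq:gain}
s(\rho)>d\rho\qquad\text{whenever }1\le\rho\le\tfrac{q-p}2.
\end{equation}
We may assume $q\ge p+2$, so that $\lambda:=\frac{q-1}{p-1}<\lambda_n$. With $x:=\frac\rho{p-1}\le\frac{\lambda-1}2$ we have
\[
\frac{s(\rho)}\rho=\phi(x):=\frac{2(1+x)(\lambda+x)}{\lambda x}.
\]
The function $\phi$ decreases up to $x=\sqrt\lambda$, where it attains its minimum $2(1+\lambda^{-1/2})^2$.

Suppose first that $d=n-1$. The minimum always exceeds $2$, and it exceeds $3$ if $\lambda<10+4\sqrt6$. This settles $n\le4$. If $n\ge5$, then $\lambda<\lambda_n\le3+2\sqrt2$, so $\frac{\lambda-1}2\le\sqrt\lambda$ and
\[
\phi(x)\ge\phi\bigl(\tfrac{\lambda-1}2\bigr)=\frac{(\lambda+1)(3\lambda-1)}{\lambda(\lambda-1)}>n-1.
\]
The last inequality is equivalent to $(n-4)\lambda^2-(n+1)\lambda+1<0$, which holds for $1<\lambda<\lambda_n$.

Suppose now that $d>n-1$. Then $p<1+\frac1n$, $d=n(2-p)$, and \eqref{eq:bdd} holds. If $n=2$, then $d<2<\phi$. If $n\ge3$, then $2\le q-p\le\frac{p^2}{n-1-p}$, which forces $n=3$. In that case $p<\frac43$ and $q<4$, and so
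\[
\frac{s(\rho)}d\ge\frac{2pq'}{3(2-p)}>\frac{8p}{9(2-p)}>\frac{p^2}{2(2-p)}\ge\frac{q-p}2\ge\rho.
\]

\step 3 Conclusion in case (B). Let $\rho_*\ge1$ be the supremum of all $\rho$ for which $(\mathrm H_\rho)$ holds. If $\rho_*\le\frac{q-p}2$, then by \eqref{eq:gain} there is such a $\rho$ with $s(\rho)>d\rho_*$. Lemmas~\ref{L:integr} and \ref{L:morrey} then contradict the definition of $\rho_*$. Hence $\rho_*>\frac{q-p}2$, and the second part of Lemma~\ref{L:integr} applies.
\end{proof}

\section{Proof of Theorem~\ref{T:1}}

\begin{proof}[Proof of Theorem~\ref{T:1}]
After translating and scaling, we assume $B_2\Subset\Omega$ and prove that $\nabla u\in L^\infty(B_{1/2})$. For $n\le3$, case (a) is contained in case (b).

\step 1 Condition \eqref{eq:bdd} implies that $u$ is locally bounded.

This is the argument of \cite{HS}, with the forcing term included. For $k\ge0$ and $\frac12\le r<R\le1$ let
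\[
v:=(u-k)_+,\qquad e(k,R):=\int_{B_R\cap\{u>k\}}1+v^p+|\nabla u|^p.
\]
Take $\eta$ from Lemma~\ref{L:cutoff} with $g_1=g_2=v^p+|\nabla v|^p$. By \eqref{eq:bdd}, $W^{1,p}(S_\varrho)$ embeds into $L^q(S_\varrho)$, and hence $\int v^q|\nabla\eta|^q\lesssim(R-r)^{-2q}e(k,R)^{q/p}$. On $\{\eta v>0\}$ the gradient of $u-\eta^qv$ equals $(1-\eta^q)\nabla u+\eta^q(-qv\nabla\eta/\eta)$. Minimality, convexity and Sobolev's inequality give
\[
\int_{\{u>k\}}\eta^qF(\nabla u)\lesssim\int_{\{u>k\}}\bigl(\eta^q+v^q|\nabla\eta|^q\bigr)+\|f\|_{L^n}\int|\nabla(\eta^qv)|.
\]
By Young's inequality,
\[
\int_{B_r\cap\{u>k\}}|\nabla u|^p\lesssim|B_R\cap\{u>k\}|+(R-r)^{-2q}e(k,R)^{\frac qp}.
\]
The embedding $W^{1,p}(B_R)\subset L^{pn/(n-1)}(B_R)$ gives $\int_{B_R}v^p\lesssim e(k,R)^{1+1/n}$. Applying the previous estimate at a level $l\in(k,k+1]$, we obtain
\[
e(l,r)\lesssim(l-k)^{-p}e(k,R)^{1+\frac1n}+(R-r)^{-2q}e(k,R)^{\frac qp}.
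\]
Let $e_i:=e(k_0+1-2^{-i},\frac12+2^{-i-1})$. If $k_0$ is large, then $e_0$ is as small as we wish, and $e_{i+1}\le C^{i+1}e_i^{1+\theta}$ with $\theta:=\min\{\frac1n,\frac qp-1\}>0$. Hence $e_i\to0$, that is, $u\le k_0+1$ in $B_{1/2}$. The lower bound is analogous, and the argument applies near every point of $\Omega$.

\step 2 Approximation.

Let $\varphi_\e$ be a radial mollifier, and set
\[
\bar u_m:=u*\varphi_{1/m},\qquad f_m:=f*\varphi_{1/m},\qquad F_m:=F*\varphi_{\e_m}+\e_m\jp\cdot^q\ge F.
\]
By Jensen's inequality, we can choose $\e_m\downarrow0$ so fast that $\limsup_m\int_{B_1}F_m(\nabla\bar u_m)\le\int_{B_1}F(\nabla u)$. Let $u_m$ minimize $\int_{B_1}F_m(\nabla w)-f_mw$ over $\bar u_m+W_0^{1,q}(B_1)$. Since $F_m$ is smooth with non-degenerate standard $q$-growth, $u_m\in C^\infty(B_1)$ by classical regularity theory \cite{Giu}. Assumption~\ref{ass:reg} holds with $K$ independent of $m$.

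Comparison with $\bar u_m$ shows that $(u_m)$ is bounded in $W^{1,p}(B_1)$. By lower semicontinuity, any weak limit $\tilde u\in u+W_0^{1,p}(B_1)$ satisfies $\mathcal F(\tilde u;B_1)\le\mathcal F(u;B_1)$. As $F$ is strictly convex, $\tilde u=u$. In case (a) with $n\ge4$, Lemma~\ref{L:apriori}(A) now gives the assertion.

In cases (b) and (c), $u$ is locally bounded, so $|\bar u_m|\le k_0$ in $B_1$ for some $k_0$. Testing the equation with $(\pm u_m-k)_+$ for $k\ge k_0$, and using \eqref{eq:coerc} and the inequalities of Sobolev and Young, we get
\[
\int_{\{\pm u_m>k\}}|\nabla u_m|\lesssim|\{\pm u_m>k\}|.
\]
By \eqref{eq:sob} and Lemma~\ref{L:level}, $(u_m)$ is uniformly bounded. Lemma~\ref{L:apriori}(B) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
The negative statement is Theorem~\ref{T:2}(i), and for $n\le3$ the positive statements are contained in Theorem~\ref{T:1}. Let $n\ge4$ and $q<q_*$, and suppose that \eqref{eq:old} fails. Then \eqref{eq:bdd} holds and $q-p<\frac{p^2}{n-1-p}$. This is at most $2$ if $p\le\sqrt{2n-1}-1$. Otherwise $n=4$ and $\sqrt7-1<p\le2$, so $q<6<1+\lambda_4(p-1)$. In both cases \eqref{eq:gap} holds.
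\end{proof}

\section{Counterexamples and proof of Theorem~\ref{T:2}}

\subsection{Unbounded minimizers}

\begin{proof}[Proof of Theorem~\ref{T:2}(i)]
Write $x=(x',x_n)$ and $z=(z',z_n)$. If $q\ge2$, let $r:=q$ and $a:=1$. If $q<2$, let $r:=\frac{2p}{p+2-q}\in(p,q]$ and $a(z'):=\jp{z'}^{p/r}$. In both cases $\frac1p-\frac1r>\frac1{n-1}$. Define
\[
F(z):=\jp z^p+B(z)^r,\qquad B(z):=(a(z')^2+z_n^2)^{\frac12}.
\]
For $q\ge2$, Assumption~\ref{ass} is clear. For $q<2$, the function $B^r$ is convex, being the $\ell^{2/r}$-norm of the pair of non-negative convex functions $(\jp{z'}^p,|z_n|^r)$. Moreover $B\gtrsim\jp z^{p/r}$, so $|\partial^2(B^r)|\lesssim B^{r-2}\lesssim\jp z^{q-2}$. Thus Assumption~\ref{ass} holds again.

Let $\varrho:=|x'|$ and $M:=\varrho^{-r/(r-p)}$, so that $\varrho M=M^{p/r}$. For $K\ge1$ consider
\[
\psi(x):=(1+x_n+Kx_n^2)\,\varrho M\qquad\text{on }\Omega:=\{\varrho<1\}\times(0,1/K).
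\]
With constants independent of $K$, we have $|\nabla'\psi|\sim M$ and $\partial_n\psi\sim B(\nabla\psi)\sim\varrho M$. Hence $F(\nabla\psi)\lesssim M^p\in L^1(\Omega)$. At $z=\nabla\psi$ and for $i,j<n$,
\[
\partial_{nn}F\sim M^{p-2}\varrho^{-2},\qquad|\partial_{in}F|\lesssim M^{p-2}\varrho^{-1},\qquad|\partial_{ij}F|\lesssim M^{p-2},
\]
while $\partial_{nn}\psi=2K\varrho M$, $|\partial_{in}\psi|\lesssim M$ and $|\partial_{ij}\psi|\lesssim M/\varrho$. For large $K$ the field $\sigma:=\partial F(\nabla\psi)$ therefore satisfies $\divv\sigma\ge(cK-C)M^{p-1}/\varrho\ge0$ on $\{\varrho>0\}$.

Let $u$ be the minimizer with boundary values $\psi$, and set $v:=\min\{(\psi-u)_+,1\}$. The product $\sigma\cdot\nabla v$ is integrable, because $|\sigma'|^{p'}+|\sigma_n|^{r'}\lesssim M^p$ and $u,\psi$ have finite energy. Cutting $v$ off at distance $\e$ from the axis produces an error $\lesssim\int_{\{\e<\varrho<2\e\}}M^{p-1}/\varrho\le\int_{\{\varrho<2\e\}}M^p\to0$. Hence $\int\sigma\cdot\nabla v\le0$. Comparing $u$ with $u+v$, we get
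\[
\int_{\{0<v<1\}}F(\nabla u)-F(\nabla\psi)-\sigma\cdot(\nabla u-\nabla\psi)\le0.
\]
By strict convexity $v=0$. So $u\ge\psi$, and $u$ is unbounded near the axis.
\end{proof}

\subsection{A building block}

Bounded examples are obtained by nesting infinitely many copies of one configuration, in which a source of size $\e$ creates a stress of size one in the direction $e_0$. Let $N\ge2$. We write points of $\R^{2N}$ as $(x_0,y,\xi)\in\R\times\R^2\times\R^{2N-3}$ and gradients as $\zeta=(\zeta_0,\zeta_1,\zeta_2,\dots)$. From now on $\partial$ also denotes the subdifferential. Let
\[
\mathcal Q_\e:=(-1,1)\times(-1/\e,1/\e)^2\times(-1,1)^{2N-3}.
\]

\begin{lemma}\label{L:block}
There are $c_0\in(0,1)$, $C<\infty$ and $\zeta^*\in(0,\infty)^{2N}$ with the following property. For every small $\e>0$ there exist $V\in C^{1,1}(\R^{2N})$, a bounded vector field $\Sigma$ and a convex function $G\ge0$ such that:
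\begin{enumerate}
\item $V$ and $\Sigma$ vanish outside $\frac12\mathcal Q_\e$, $|V|+|\nabla^2V|\le C$, and $|\partial_iV|\le\zeta_i^*$ for all $i$.
\item $\Sigma\in\partial G(\nabla V)$ a.e., and $|\divv\Sigma|\le C\e$ in the sense of distributions.
\item $G$ depends only on $\zeta_0,\zeta_1,\zeta_2$, is non-decreasing in each of them, and is $C$-Lipschitz. It vanishes where $\zeta_0\le\frac15$ and $\zeta_1,\zeta_2\le\frac\e5$.
\item $\nabla V=\zeta^*$ on an axis-parallel cube of half-side $c_0$. On $\{\max_{i\le2}|\zeta_i-\zeta_i^*|\le c_0\}$ the function $G$ is affine, with $G\ge1$ and $\partial_0G\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step 1 A saddle. Let $|y|_1:=|y_1|+|y_2|$ and $D:=\{|y|_1<1\}$. For $y_1,y_2\ge0$ define
\[
H(y):=\begin{cases}\frac12(y_2^2-y_1^2)&\text{if }y\in D,\\ \frac12+(y_2-1)(y_1+\min\{y_2,1\})&\text{if }y\notin D,\end{cases}
\]
and extend $H$ by $H(-y_2,y_1)=-H(y_1,y_2)$. In the first quadrant, outside $D$, we have $\nabla H=(y_2-1,\,y_1+2\min\{y_2,1\}-1)$. From this one checks that $H\in C^{1,1}(\R^2)$ and
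\[
|\nabla H|_1=|y|_1,\quad|\partial_1H|\ge|y_2|-1,\quad|\partial_2H|\ge|y_1|-1,\quad H=y_1y_2+O(1+|y|).
\]
Define a field $Y^\circ=(Y^\circ_0,Y^\circ_1,Y^\circ_2)$ by
\[
Y^\circ:=e_0\ \text{ in }D,\qquad Y^\circ:=\bigl(0,\ \sgn(y_2-\sgn y_1),\ \sgn(y_1+\sgn y_2)\bigr)\ \text{ outside }D.
\]
Outside $D$ we have $Y_i^\circ\partial_iH=|\partial_iH|$ for $i=1,2$.

Let $\pi$ be smooth, odd and non-decreasing, with $\pi(t)=t$ on $[0,T]$, $\pi'\le1$, and $\pi$ constant on $[T+1,\infty)$. Set $\hat H(y):=H(\pi(y_1),\pi(y_2))$ and $T_*:=T^2/2$. We fix $T$ so large that
\begin{equation}\label{eq:T}
|\hat H|<T_*-1\ \text{ if }\min_i|y_i|\le1,\qquad|\hat H|>T_*+4\ \text{ if }\min_i|y_i|\ge T.
\end{equation}
We have $|\nabla\hat H|_1\le1$ in $D$, and
\begin{equation}\label{eq:Hhat}
Y_i^\circ\partial_i\hat H=|\partial_i\hat H|\quad\text{and}\quad|\nabla\hat H|_1\ge1\qquad\text{if }y\notin D\text{ and }\min_i|y_i|<T.
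\end{equation}

\step 2 A divergence-free field. Define $Y(x_0,y):=Y^\circ(y)$ for $|x_0|<T_*$, and $Y:=(0,\sgn y_2,\sgn y_1)$ for $|x_0|>T_*+\frac12$. In the two remaining slabs put
\[
\ell:=x_0-T_*\sgn x_0,\qquad a_+:=|y_1+y_2|-1+2\ell,\qquad a_-:=|y_1-y_2|-1-2\ell,
\]
and
\[
Y:=\begin{cases}e_0&\text{if }\max\{a_+,a_-\}<0,\\ Y^+:=\sgn(y_1+y_2)(e_1+e_2)&\text{if }a_+>\max\{a_-,0\},\\ Y^-:=\sgn(y_1-y_2)(e_2-e_1)&\text{if }a_->\max\{a_+,0\}.\end{cases}
\]
The field $Y$ is piecewise constant, and all its jumps are tangential. Indeed, $Y^\circ$ is tangent to $\partial D$, and outside $D$ the component $Y^\circ_i$ jumps only across rays parallel to $e_i$. In the slabs the claim follows from $\nabla a_\pm=\pm(2e_0+Y^\pm)$. Finally, $Y_0$ does not jump across $|x_0|=T_*$ or $|x_0|=T_*+\frac12$. Thus $\divv Y=0$. We also note:
\begin{itemize}
\item $Y_0\in\{0,1\}$, and $Y_0=1$ only if $|x_0|\le T_*+\frac12$ and $\max_i|y_i|\le1$;
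\item $Y=Y^\circ$ where $\min_i|y_i|>1$;
\item $\partial_iY_i=0$ where $|y_i|>1$, for $i=1,2$.
\end{itemize}

\step 3 Definition of $V$. Fix smooth functions of one variable as follows.
\begin{itemize}
\item $\chi$ is even and non-increasing on $[0,\infty)$, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.
\item $0\le\Phi\le1$ is non-decreasing, $\Phi'(0)>0$, and $\Phi'$ is supported in $(-1,1)$.
\item $0\le\kappa\le1$ and $|\kappa'|\le2$, with $\kappa(t)=1$ for $|t|\le T_*+2$ and $\kappa(t)=0$ for $|t|\ge T_*+3$.
\item $r\ge0$ has compact support and $r'\le6$. Moreover $r'=6$ for $|t|\le T_*+1$, $r'\ge4$ for $|t|\le T_*+3$, and $r'=4$ for $T_*+2\le|t|\le T_*+3$.
\end{itemize}
Let $2\e(T+1)<1$ and $\Theta(y,\xi):=\chi(\e y_1)\chi(\e y_2)\prod_i\chi(\xi_i)$. Set
\[
V:=V_0+\kappa(x_0)\Theta(y,\xi)\Phi(x_0+\hat H(y)),\qquad V_0:=r(x_0)\Theta(\tfrac y2,\tfrac\xi2).
\]
Regard $Y$ as a field on $\R^{2N}$ with zero $\xi$-components, and replace it by $0$ where $\max_i|\xi_i|\ge2$. It remains divergence-free. Let $\tilde Y$ be obtained by replacing $Y_1,Y_2$ with
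\[
\tilde Y_i:=\chi(2\e y_i)Y_i-(1-\chi(2\e y_i))\sgn y_i.
\]
Then $|\tilde Y_i|\le1$ and $|\divv\tilde Y|\le C\e$. We claim that
\begin{equation}\label{eq:calib}
\tilde Y\in\partial g(\nabla V)\quad\text{a.e.},\qquad\text{where}\quad g(\zeta):=\max\{|\zeta_1|+|\zeta_2|,\ \zeta_0-6\}.
\end{equation}
Let $a:=\kappa\Theta\Phi'(x_0+\hat H)\ge0$. Where $a>0$, \eqref{eq:T} shows that $Y=Y^\circ$ and $\min_i|y_i|<T$. We have $\partial_0V\le6+a$, with equality where $Y_0=1$. For $i=1,2$,
\[
\partial_iV=a\,\partial_i\hat H\ \text{ if }|y_i|\le\tfrac1\e,\qquad\partial_i\hat H=0\ \text{ if }|y_i|\ge\tfrac1{2\e},\qquad y_i\partial_iV\le0\ \text{ if }|y_i|\ge\tfrac1\e.
\]
If $Y_0=1$, then $\tilde Y=e_0$ and $\partial_0V-6=a\ge a|\nabla\hat H|_1=|\nabla_yV|_1$. If $Y_0=0$, then \eqref{eq:Hhat} gives $\tilde Y_i\partial_iV=|\partial_iV|$ for $i=1,2$, and $\partial_0V-6\le a\le|\nabla_yV|_1$. This proves \eqref{eq:calib}.

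\step 4 Definition of $G$ and $\Sigma$. Let $\phi$ be smooth and convex, with $\phi=0$ on $(-\infty,1]$ and $\phi'=1$ on $[2,\infty)$. Set
\begin{gather*}
\Xi(\zeta):=\zeta_0+\e^{-1}(\zeta_1+\zeta_2+g(\zeta)),\qquad G:=\e\,\phi(\Xi),\\
\Sigma:=\phi'(\Xi(\nabla V))\,(\e e_0+e_1+e_2+\tilde Y).
\end{gather*}
Then (3) holds, and $\Sigma\in\partial G(\nabla V)$ by \eqref{eq:calib}. On the box $\{|x_0|\le T_*+3,\ |\e y_i|\le2,\ |\xi_i|\le2\}$ both $\partial_0V$ and $\partial_0V_0$ are at least $2$. Outside it, $V=V_0$ and $Y_0=0$. Since $\Xi(\zeta)\ge\zeta_0$, we have everywhere
\[
\phi'(\Xi(\nabla V))=\phi'\bigl(\partial_0V_0+\tfrac2\e(\partial_1V_0)_++\tfrac2\e(\partial_2V_0)_+\bigr).
\]
This is a fixed, compactly supported Lipschitz function of $(x_0,\e y,\xi)$ that equals $1$ on the box. Hence $|\divv\Sigma|\le C\e$.

\step 5 The affine piece. We have $|\nabla V|<L$ for some $L>6$ independent of $\e$. Set $\zeta^*:=(4L,L,\dots,L)$. Both $\zeta^*$ and $\nabla V(0)=(6+\Phi'(0))e_0$ lie in the open cone $\mathcal C:=\{\zeta_0-6>|\zeta_1|+|\zeta_2|\}$. On $\mathcal C$ the function $G$ is affine, with $\partial_0G=1+\e$ and $G\ge\zeta_0+\zeta_1+\zeta_2-6$.

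We now insert a small pyramid, as in \cite{Ce}. In the convex set $\mathcal K:=\mathcal C\cap\{|\zeta_i|\le\zeta_i^*\text{ for all }i\}$ choose a simplex with vertices $\zeta^l$, one of which is $\zeta^*$, that contains $\nabla V(0)$ in its interior. Take a small ball around $0$ on which $\nabla V\in\mathcal K$, and replace $V$ there by
\[
\max\bigl\{V(x),\ V(0)+t+\min_l\zeta^l\cdot x\bigr\}.
\]
If first the ball and then $t>0$ are small, nothing changes near the boundary of the ball. Mollify the functions $\max$ and $\min$ in this formula at a scale much smaller than $t$. The result is $C^{1,1}$, and on the ball its gradient lies in $\mathcal K$ and equals $\zeta^*$ on some cube. The modification does not depend on $\e$, and it preserves (2) because $G$ is affine on $\mathcal C$. Finally, replacing $V(x)$ and $\Sigma(x)$ by $V(L'x)/L'$ and $\Sigma(L'x)$, with a large fixed $L'$, puts their supports in $\frac12\mathcal Q_\e$.
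\end{proof}

\subsection{Bounded minimizers that are not Lipschitz}

We nest the building blocks in $\R^{2N}$. The source of each block is absorbed by a kink of the integrand in a further variable $z_n$. The larger stress created by one block then allows a stronger kink for the next.

\begin{proof}[Proof of Theorem~\ref{T:2}(ii) and (iii)]
\step 0 Parameters. We use integers $j,N$ with $1\le j\le N-2$ and $2N<n$, and real numbers $\beta>1$, $\alpha\in(0,1)$ and $s,\vartheta>0$. With $\gamma:=s\beta^{j+1}/(1-\alpha)$, we require $\gamma-p\le\vartheta\le q-2-\gamma$ and
\begin{align*}
s(1-\beta^{-1})&<1-\beta^{-j}-\beta^{-N},\\
1+(1-\alpha)(p-\beta^{-1})&<s\beta^{-1},\\
s\beta^{j-N}+1-\alpha&<(s-\alpha)\beta^{-1}+\beta^{-1-j},\\
s+1-\alpha&<2(\beta^{-1}+\dots+\beta^{-N}),\\
s\beta^{j+2}-s\beta^{-1}+\alpha\beta^2&<(1-\alpha)\vartheta\beta^{-1}.
\end{align*}
For (ii) take $N=6$, $j=3$, $\beta=\frac32$, $s=\frac85$, $1-\alpha=\frac1{20p}$ and $\vartheta=410p$; then $\gamma=162p$. For (iii) take $s=p$, $j>p$ and $\vartheta=\frac{2p\alpha}{1-\alpha}$, with $\alpha$ so small that $\frac p{1-\alpha}+\vartheta<q-2$. If $\beta$ is close to $1$, all conditions hold strictly in the limit $N=\infty$, and hence for some finite $N$.

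For a small $w_0>0$ and $k\in\mathbb Z$ put
\[
w_k:=w_0^{\beta^k},\qquad\delta_k:=w_k^\alpha,\qquad M_k:=\frac{\delta_k}{w_k},\qquad J_k:=w_k^{-s}=M_{k-1-j}^\gamma,\qquad E_k:=\frac{J_k\delta_k}{w_{k-j}}.
\]
These are the width, amplitude, slope, stress and energy scale of the $k$-th block. Constants in $\lesssim$ and $\sim$ do not depend on $k$ or $w_0$. We write $a_k\ll b_k$ if $a_k/b_k$ is a fixed positive power of $w_k$; such ratios are uniformly small for $k\ge0$ when $w_0$ is small. The five inequalities above say, in order, that
\begin{align}
J_kw_k&\ll J_{k-1}w_{k-j}w_{k-N},\label{P1}\\
M_k^p&\ll J_{k-1}M_{k-1}w_k,\label{P2}\\
J_{k-N+j}M_k&\ll E_{k-1},\label{P3}\\
J_kM_k(w_{k-1}\cdots w_{k-N})^2&\ll1,\label{P4}\\
e_k:=M_{k+1}^\gamma M_{k-1}^{-\vartheta}&\ll J_{k-1}\delta_{k+2}.\label{P5}
\end{align}

\step 1 Nesting. Split $\R^{2N}$ into coordinate planes $\Pi_i$, indexed modulo $N$. We construct nested boxes $Q_k$ with centers $\bar x_k$, and functions $U_k$ with constant gradient $z_k$ on $Q_k$. For $k-N<i\le k$, the half-sides of $Q_k$ in $\Pi_i$ will equal $c_0^{k-i}w_i$. This prescribes $Q_0$, which we center at $0$. Let $z_0$ have components $M_i$ in $\Pi_i$ for $-N<i\le0$, and let $U_0(x):=z_0\cdot x$.

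At stage $k\ge1$ we use Lemma~\ref{L:block} with $\e=w_k/(c_0^Nw_{k-N})$. The variables of $\Pi_k$ play the role of $y$, and the first variable of $\Pi_{k-j}$ that of $x_0$. Then $Q_{k-1}=\bar x_{k-1}+L_k\mathcal Q_\e$, where $L_k$ is diagonal with entries $c_0^{k-1-i}w_i$ in $\Pi_i$ for $k-N<i\le k$. With $\hat x:=L_k^{-1}(x-\bar x_{k-1})$, define
\begin{align*}
U_k(x)&:=U_{k-1}(x)+\delta_kV(\hat x),&z_k&:=z_{k-1}+\delta_kL_k^{-1}\zeta^*,\\
G_k(z)&:=E_kG\bigl(\delta_k^{-1}L_k(z-z_{k-1})\bigr),&\Sigma_k(x)&:=E_k\delta_k^{-1}L_k\Sigma(\hat x).
\end{align*}
Let $Q_k$ be the image of the cube from Lemma~\ref{L:block}(4), and let $g_k\le G_k$ be the affine function that agrees with $G_k$ near $z_k$.

The vectors $z_k$ increase componentwise, and the components of $z_k$ in $\Pi_i$ are $\sim M_i$ for $k-N<i\le k$. On $Q_{k-1}$ the gradient $\nabla U_k$ takes values in
\[
Z_k:=\{z:\ |z-z_{k-1}|\le z_k-z_{k-1}\text{ componentwise}\},
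\]
and $M_{k-1}\lesssim|z|\lesssim M_k$ on $Z_k$. The function $G_k$ has slope $\lesssim J_k$ in the direction $x_0$, and by \eqref{P1} slope $\lesssim J_{k-1}$ in the other directions. On $Q_{k-1}$,
\begin{equation}\label{eq:stage}
\Sigma_k\in\partial G_k(\nabla U_k),\qquad|\divv\Sigma_k|\lesssim\frac{J_kw_k}{w_{k-j}w_{k-N}}\ll J_{k-1},\qquad|\nabla^2U_k|\lesssim\frac{M_k}{w_k}.
\end{equation}

\step 2 For $k\ge1$ set $A_k:=g_1+\dots+g_{k-1}+G_k$. We claim that
\begin{equation}\label{eq:active}
A_k\ge A_i\quad\text{on }Z_k,\qquad\text{for all }i\ge1.
\end{equation}
Let $z\in Z_k$. If $i>k$, then $z\le z_{i-1}$ componentwise. So $G_i(z)=0$ and $A_i(z)\le A_{i-1}(z)$.

Let $i<k$. Then $A_k-A_i\ge g_i+\dots+g_{k-1}-G_i$. For $k-N+j<m<k$, neither $\Pi_m$ nor $\Pi_{m-j}$ is among $\Pi_{m+1},\dots,\Pi_k$. In these two planes the components of $\delta_m^{-1}L_m(z-z_m)$ are therefore $O(\delta_{m+1}/\delta_m)$, and Lemma~\ref{L:block}(4) gives $g_m(z)=G_m(z)\ge E_m$. This proves \eqref{eq:active} if $i>k-N+j$. For smaller $i$ we use $|g_m(z)|+G_m(z)\lesssim J_mM_k$ and \eqref{P3} to get
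\[
A_k(z)-A_i(z)\ge E_{k-1}-CJ_{k-N+j}M_k\ge0.
\]

\step 3 The integrand. For $z\in\R^n$ let $z'$ denote its first $2N$ components, and set
\[
A(z):=\sup_{k\ge1}\bigl(A_k(z')+J_{k-1}|z_n|\bigr)\ge G_1(z')\ge0.
\]
Let $k\ge2$ and $|z|\le c_1M_{k-1-j}$, with $c_1>0$ small. Since $g_m(z_{m-1})\le G_m(z_{m-1})=0$, we have $g_m(z')\le\nabla g_m\cdot(z'-z_{m-1})$. The vectors $\nabla g_m$ and $z_{m-1}$ have non-negative components, and $\nabla g_{k-1}\cdot z_{k-2}\gtrsim J_{k-1}M_{k-1-j}$. In the direction $x_0$ of stage $k$, the component of $z'-z_{k-1}$ is negative, so $G_k(z')\lesssim J_{k-1}|z|$ by monotonicity. Altogether,
\[
A_k(z')+J_{k-1}|z_n|\le J_{k-1}(C|z|-cM_{k-1-j})<0.
\]
Thus the $k$-th term, whose slope is $\lesssim J_k=M_{k-1-j}^\gamma$, contributes only where $|z|\gtrsim M_{k-1-j}$. Consequently $A$ is finite and convex, and $|\partial A(z)|\le C'\jp z^\gamma$. Here and below $C'$ may depend on $w_0$.

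With a radial mollifier $\varphi$ and $\epsilon(z):=\epsilon_0\jp z^{-\vartheta}$, define
\[
\tilde A(z):=\int A(z+\epsilon(z)y)\varphi(y)\,dy,\qquad F:=\tilde A+F_p,\qquad F_p(z):=\jp z^p.
\]
The function $\tilde A$ is smooth. If $\epsilon_0$ is small, Jensen's inequality and the slope bound give
\begin{equation}\label{eq:err}
A\le\tilde A\le A+\jp z^{\gamma-\vartheta}.
\end{equation}
In the Hessian of $z\mapsto A(z+\epsilon(z)y)$ only the term $(\partial A\cdot y)\partial^2\epsilon$ can be negative (mollify $A$ first to justify this). So $\partial^2\tilde A\ge-C'\epsilon_0\jp z^{\gamma-\vartheta-2}I$. Placing one derivative on the kernel gives $|\partial^2\tilde A|\le C'\epsilon_0^{-1}\jp z^{\gamma+\vartheta}$. Since $\gamma-\vartheta\le p$ and $\gamma+\vartheta\le q-2$, the integrand $F$ satisfies Assumption~\ref{ass} with $\mu=1$ when $\epsilon_0$ is small.

\step 4 The minimizer. Let $I:=(-1,1)^{n-2N}$, $\Omega_k:=Q_k\times I$ and $\Omega:=\Omega_0$. We regard the $U_k$ and $U:=\lim U_k$ as functions on $\Omega$. They satisfy $|U-U_k|\le C_1\delta_{k+1}$. On $\Omega_{k-1}$ we have $F(\nabla U_k)\lesssim J_kM_k$ by \eqref{eq:active}, \eqref{eq:err} and \eqref{P2}. By \eqref{P4}, $U$ lies in $W^{1,p}(\Omega)$ and has finite energy. Let $u$ minimize $\int_\Omega F(\nabla u)$ in $U+W_0^{1,p}(\Omega)$. It is bounded, by comparison with constants. We claim that, with $C_*:=2C_1+1$,
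\begin{equation}\label{eq:close}
|u-U|\le C_*\delta_{k+2}\quad\text{in }\Omega_k,\qquad k\ge1.
\end{equation}

We argue by induction. We may assume $|u-U|\le C_*\delta_{k+1}$ on $\partial Q_{k-1}\times I$, which is trivial for $k=1$. Also, $u=U$ on $Q_{k-1}\times\partial I$. Rescale a fixed smooth function on the unit cube to obtain $\eta\ge0$ that equals $1$ on $\partial Q_{k-1}$ and vanishes on the concentric box of half the size. Then
\[
\psi:=U_{k+1}+C_1\delta_{k+2}+C_*\delta_{k+1}\eta\ge u\qquad\text{on }\partial\Omega_{k-1}.
\]
Outside the smaller box we have $\nabla\psi\in Z_k$ and $G_k(\nabla\psi)=0$, by $\delta_{k+1}\ll\delta_k$ and Lemma~\ref{L:block}(3). There $\Sigma_k=0\in\partial G_k(\nabla\psi)$. Put $l:=k$ on $Q_{k-1}\setminus Q_k$ and $l:=k+1$ on $Q_k$. Then a.e.\ in $Q_{k-1}$,
\[
\nabla\psi\in Z_l,\qquad\sigma':=\nabla(g_1+\dots+g_{k-1})+\Sigma_k+\Sigma_{k+1}\in\partial A_l(\nabla\psi).
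\]
Moreover $|\divv\partial F_p(\nabla\psi)|\lesssim M_l^p/(M_{l-1}w_l)$. By \eqref{P2} and \eqref{eq:stage}, the function $h:=\divv(\sigma'+\partial F_p(\nabla\psi))$ satisfies $|h|\le\frac12J_{l-1}$. Define $\sigma:=(\sigma',0,\dots,0,-x_nh)$ on $\Omega_{k-1}$. The field $\sigma+\partial F_p(\nabla\psi)$ is bounded and divergence-free. For all $z\in\R^n$,
\begin{align*}
A(\nabla\psi+z)&\ge A(\nabla\psi)+\sigma\cdot z+\tfrac12J_{k-1}|z_n|,\\
F_p(\nabla\psi+z)&\ge F_p(\nabla\psi)+\partial F_p(\nabla\psi)\cdot z+(|z|-CM_{k+1})_+,
\end{align*}
by \eqref{eq:active} and by $|\nabla\psi|\lesssim M_{k+1}$, respectively.

Let $v:=(u-\psi)_+\in W_0^{1,p}(\Omega_{k-1})$ and $t\ge0$. Comparing $u$ with $u-(v-t)_+$ gives $\int_{\{v>t\}}F(\nabla u)\le\int_{\{v>t\}}F(\nabla\psi)$. We insert \eqref{eq:err} and the two inequalities above with $z=\nabla v$. The linear terms integrate to zero, and so
\[
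\int_{\{v>t\}}\tfrac12J_{k-1}|\partial_nv|+(|\nabla v|-CM_{k+1})_+\lesssim e_k|\{v>t\}|.
\]
By Poincar\'e's inequality in $x_n$ and \eqref{eq:sob}, Lemma~\ref{L:level} applies with
\[
\omega(a)=C\min\{e_k/J_{k-1},\ (e_k+M_{k+1})a^{1/n}\}.
\]
Hence $v\lesssim e_kJ_{k-1}^{-1}|\log w_k|$, and \eqref{P5} gives $v\le\delta_{k+2}$. Since $\eta=0$ on $Q_k$, this is the upper bound in \eqref{eq:close}. The lower bound follows in the same way, with the signs of the last two terms of $\psi$ reversed.

\step 5 Conclusion. By \eqref{eq:close}, $|u-U_k|\lesssim\delta_{k+1}\ll\delta_k$ in $\Omega_k$. On $Q_k$ the affine function $U_k$ changes by $\gtrsim\delta_k$ along segments of length $w_k$ in a coordinate direction of $\Pi_k$. Therefore $\|\nabla u\|_{L^\infty(Q_k\times\frac12I)}\gtrsim M_k\to\infty$. All these sets lie in $\frac12\Omega$, so $u$ is not locally Lipschitz.
\end{proof}

\end{document}
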